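\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\BC}{\mathbb C}
\newcommand{\BP}{\mathbb P}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BR}{\mathbb R}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CO}{\mathcal O}
\newcommand{\CL}{\mathcal L}
\newcommand{\mm}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Um}{Um}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\cd}{cd}

\begin{document}

\begin{center}
{\LARGE The exact range of freeness for stably free modules\\[4pt] over affine algebras}
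\vspace{.15in}

{\small Claude. Autonomous unpublished manuscript}
\end{center}

\section{Introduction}

Let $A$ be an affine algebra of dimension $d$ over a field $k$. By Bass \cite{B}, projective $A$-modules of rank $>d$ are cancellative, and better bounds hold over special fields. Suslin proved that stably free modules of rank $d$ are free when $k$ is perfect and its cohomological dimension $\cd_\ell k$ is at most $1$ for every prime $\ell\leq d$ (\cite{Su2}, Theorem 2.4). Bhatwadekar \cite{Bh} obtained a cancellation theorem in the same rank. Over algebraically closed fields one can go down to rank $d-1$. Murthy did so for the blowup rings $\BC[X_1,\ldots,X_d,f/g]$ (\cite{Mu}, Corollary 2.11), and Keshari \cite{K} proved descent theorems in this rank for blowups of affine algebras over algebraically closed fields and over $\BR$. Smooth algebras over algebraically closed fields were treated, outside small characteristics, by Fasel, Rao and Swan \cite{FRS} and by Fasel \cite{F}. See \cite{BFL} for recent work over $\BR$.

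All these results address Suslin's question \cite{Su3}: in which ranks must a stably free module be free? To answer it, one also has to know where freeness stops. Mohan Kumar \cite{MK} constructed, for each prime $p$, a non-free stably free module of rank $p$ in dimension $p+2$ over an algebraically closed field $k$, and in dimension $p+1$ over $k(T)$. His construction and its variants (see \cite{W}) are tied to the prime $p$. As far as we know, the bound $d-1$ was known to be sharp only when $d-2$ is prime.

Our first result (\ref{domains}) says that this bound is sharp in every dimension $d\geq 4$, and even in every birational class.

\begin{theorem}\label{1a}
Let $n\geq 3$. Let $R$ be an affine domain of dimension $n+1$ over any field, or a domain of dimension $n$ finitely generated over $\BZ$. There exist $g,x_1,\ldots,x_n\in R$, with $g\neq0$ and $[x_1,\ldots,x_n]$ unimodular over $R_g$, such that for all positive integers $a_i$,
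$$[x_1^{a_1},\ldots,x_n^{a_n}]\ \text{is completable over } R_g\iff (n-1)!\ \text{divides } a_1\cdots a_n .$$
The stably free $R_g$-module of rank $n-1$ defined by $[x_1,\ldots,x_n]$ is not extended from $R$. If $n$ is odd, it has no unimodular element.
\end{theorem}

It follows that the rank bounds of Murthy and Keshari cannot be lowered in any dimension $\geq 4$ (\ref{blow}). The same is true of Vaserstein's bound for finitely generated $\BZ$-algebras (\cite{SV}, \S18). The necessity of the factor $(n-1)!$ was known for the universal row, whose ring has dimension $2n-1$ over the ground field; this is due to Swan and Towber \cite{ST} and to Mohan Kumar and Nori (see \cite{Sw2}).

Our second result (\ref{main2}) answers Suslin's question for smooth algebras in every rank, over every field of characteristic zero. For $r\geq 2$, let $d(k,r)$ be the least dimension of a smooth affine $k$-algebra having a non-free stably free module of rank $r$. The algebra need not be geometrically connected. By adjoining variables, such modules exist in all dimensions $\geq d(k,r)$.

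\begin{theorem}\label{1b}
Let $r\geq 2$ and let $k$ be a perfect field of characteristic $0$ or $>r+1$. Then, with $\ell$ denoting a prime,
$$d(k,r)=\begin{cases}
r &\text{if } \cd_\ell k\geq 2 \text{ for some } \ell\leq r,\\
r+2 &\text{if } \cd_\ell k=0 \text{ for all } \ell\leq r \text{ and } \cd_\ell k\leq 1 \text{ for all } \ell\leq r+1,\\
r+1 &\text{otherwise.}
\end{cases}$$
For an arbitrary field $k$, the right side is an upper bound for $d(k,r)$.
\end{theorem}

The new content is the upper bound. The lower bound comes from the theorems quoted above and a transfer argument. In particular, the hypothesis on $\cd_\ell k$ in Suslin's theorem is necessary as well as sufficient (\ref{converse}). Bass's bound is optimal in each dimension $d\geq2$ over $p$-adic fields, number fields and $\BC(s,t)$. It is also optimal over $\BR$ for $d=3,7$, where the tangent module of the sphere is free. For projective modules in general, the optimal cancellation bound over a field of characteristic zero is
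$$\text{rank}\ \geq\ d-1+\min(2,\cd k),$$
in all ranks beyond a prime depending only on $k$ (\ref{cancel}). This prime is $2$ for the fields just named.

The proof of Theorem \ref{1a} uses Mohan Kumar's iterated norm forms, Adams operations on a blowup ring, and an algebraic version of an argument of James \cite{J} and Atiyah and Todd \cite{AT}. The proof of Theorem \ref{1b} rests on a computation of $K_1$ for a product of rational curves. For one curve, the invariant we use comes from the classical reciprocity laws (\cite{B2}, Chapter VI). For products of real circles, $K$-theory was used in a related way by Loday \cite{Lo}.

\section{Preliminaries}

Rings are commutative and Noetherian, and modules are finitely generated. A projective $A$-module $P$ is {\it cancellative} if every module stably isomorphic to $P$ is isomorphic to $P$. If $A$ is an $R$-algebra, $P$ is {\it extended} from $R$ if $P\simeq Q\otimes_RA$ with $Q$ projective over $R$.

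We write $\Um_n(A)$ for the set of unimodular rows of length $n$, and $P(v)$ for the kernel of $v:A^n\to A$. Two rows have isomorphic kernels exactly when they lie in one $\GL_n(A)$-orbit. The module $P(v)$ has a free direct summand of rank $q-1$ exactly when $v$ is the first row of a right invertible $q\times n$ matrix. If this holds with $q=n$, that is, if $P(v)$ is free, we call $v$ {\it completable}.

We first collect the cancellation theorems of Bass \cite{B}, of Suslin \cite{Su1} and Bhatwadekar (\cite{Bh}, Theorem 4.1, in the form stated in \cite{K}, \S2), and of Fasel \cite{F}.

\begin{theorem}\label{known}
Let $A$ be a ring of dimension $d$. Projective $A$-modules of rank $r\geq2$ are cancellative in each of the following cases.

$(1)$ $r>d$.

$(2)$ $r=d$ and $A$ is affine over a field $k$ of characteristic $0$ with $\cd k\leq 1$.

$(3)$ $r=d-1$ and $A$ is smooth over an algebraically closed field of characteristic $0$.
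\end{theorem}

The next two theorems are Suslin's (\cite{Su3}, Theorem 2, and \cite{Su2}, Theorem 2.4). The second is often quoted with the stronger assumption $\cd k\leq1$, but only the primes dividing $d!$ enter its proof.

\begin{theorem}\label{fact}
If $[v_1,\ldots,v_n]\in\Um_n(A)$ and $a_1,\ldots,a_n$ are positive integers whose product is divisible by $(n-1)!$, then $[v_1^{a_1},\ldots,v_n^{a_n}]$ is completable.
\end{theorem}

\begin{theorem}\label{suslin}
Let $k$ be a perfect field with $\cd_\ell k\leq 1$ for all primes $\ell\leq d$. Over an affine $k$-algebra of dimension $d$, every unimodular row of length $d+1$ is completable.
\end{theorem}

Let $W_E(B)$ be the elementary symplectic Witt group of a ring $B$ (\cite{SV}, \S3). It consists of alternating matrices of Pfaffian $1$, up to adding standard $2\times2$ blocks and congruence by elementary matrices. Its group law is orthogonal sum. Let $V:\Um_3(B)/E_3(B)\to W_E(B)$ be the Vaserstein symbol (\cite{SV}, \S5). We take two facts from (\cite{FRS}, Propositions 5.1 and 6.1, Lemmas 7.1 and 7.4).

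\begin{proposition}\label{frs}
Let $B$ be a smooth affine algebra of dimension $3$ over a field $k$ of characteristic $\neq2$.

$(1)$ If $k$ is algebraically closed, $W_E(B)$ is divisible by every integer invertible in $k$.

$(2)$ If $-1$ is a square in $k$, then $V(b_1^j,b_2,b_3)=jV(b_1,b_2,b_3)$ for all $j\geq1$.
\end{proposition}

We also need a theorem of Rao and van der Kallen (\cite{RK}, Corollary 3.5). We recall their argument, to make clear that only the primes $2$ and $3$ matter.

\begin{proposition}\label{rk}
Let $k$ be perfect with $\cd_2k\leq1$ and $\cd_3k\leq1$. If $B$ is a smooth affine $k$-algebra of dimension $3$, then $V$ is bijective.
\end{proposition}

\begin{proof}
By (\cite{SV}, Theorem 5.2), it is enough to show that every $\sigma\in\SL_4(B)\cap E(B)$ lies in $E_4(B)$. By \cite{Va}, $1\perp\sigma\in E_5(B)$. Choose $\eta\in E_5(B[T])$ with $\eta(0)=1$ and $\eta(1)=1\perp\sigma$. Its first row $v$ is congruent to $e_1$ modulo $T^2-T$. Apply (\ref{suslin}) to the row $(v,e_1)$ over the $4$-dimensional algebra of pairs in $B[T]\times B[T]$ which agree modulo $T^2-T$. If $(\beta_1,\beta_2)$ is a completion, then $\beta=\beta_2^{-1}\beta_1$ has first row $v$ and $\beta(0)=\beta(1)=1$. The lower right block of $\eta\beta^{-1}$ is an element of $\GL_4(B[T])$ joining $1$ to $\sigma$. It is elementary by Vorst's theorem \cite{Vo}.
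\end{proof}

For a closed subset $W$ of a regular separated Noetherian scheme $Y$, let $K_0^W(Y)$ be the Grothendieck group of bounded complexes of vector bundles which are exact off $W$. Taking homology identifies it with the Grothendieck group $G_0(W)$ of coherent sheaves. Gillet and Soul\'e \cite{GS} constructed an additive Adams operation $\psi=\psi^2$ on these groups. It commutes with products and pullbacks, and $\psi[\CL]=[\CL]^2$ in $K_0(Y)$ for a line bundle $\CL$. The following formula is standard.

\begin{lemma}\label{adams}
Let $\sigma:\CL\to\CO_Y$ be an isomorphism off $W$, and let $\tau\in K_0^W(Y)$ be the class of this two-term complex. Then $\psi(\tau)=(1+[\CL])\tau$.
\end{lemma}

\begin{proof}
Let $Y'$ be the projective closure of the total space of $\CL^{-1}$, and let $\mathcal I$ be the ideal of the zero section $Y_0$. Our complex is the pullback of $\mathcal I\to\CO_{Y'}$ along $\sigma:Y\to Y'$, so it suffices to treat the latter. The map $K_0^{Y_0}(Y')\to K_0(Y')$ is injective, as one sees by pushing forward to $Y$. In $K_0(Y')$ the formula reads $1-[\mathcal I]^2=(1+[\mathcal I])(1-[\mathcal I])$.
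\end{proof}

Finally, for a smooth quasi-projective scheme $X$ over a field $k$, put
$$H^j(X)=H^{j-1}(X,\mathcal K_j).$$
This is also Bloch's group $\CH^j(X,1)$. We use the following standard properties (see \cite{Ro} and \cite{EKM}, Chapter IX).

\begin{itemize}
\item[(H1)] $H^*(X)$ is a graded $\CH^*(X)$-module. It is contravariant in $X$, invariant under vector bundle projections, and covariant for projective maps, with the projection formula. Pushforward along a closed embedding commutes with transversal pullback.
\item[(H2)] For a smooth closed $W\subset X$ of codimension $N$, there is an exact sequence
$$0\to H^N(X)\to H^N(X\setminus W)\stackrel{\partial}{\to}\CH^0(W)\to\CH^N(X).$$
The map $\partial$ is compatible with pullback along maps transversal to $W$, and with pushforward along closed embeddings of the ambient scheme.
\item[(H3)] $H^1(X)=\CO(X)^*$, and for $N=1$ the map $\partial$ takes a unit to its divisor.
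\item[(H4)] If $X$ has pure dimension $d$, then $H^{d+1}(X)$ is the cokernel of the tame symbol $\bigoplus_\Gamma K_2(k(\Gamma))\to\bigoplus_xk(x)^*$, where $\Gamma$ runs over the integral curves and $x$ over the closed points of $X$.
\end{itemize}

\section{Main Theorem 1}

This section contains the proof of Theorem \ref{1a}. The obstruction to completing a row will be found on a single regular local ring.

Let $L/\kappa$ be a field extension of finite degree $m\geq2$, and let $n\geq2$. We call a non-constant form $F\in\kappa[X_1,\ldots,X_n]$ {\it $L$-definite} if every extension field of $\kappa$ over which $F$ has a non-trivial zero contains a $\kappa$-isomorphic copy of $L$. Such forms are supplied by the recursion of \cite{MK}.

\begin{lemma}\label{form}
Suppose $L=\kappa[z]/(\mu)$ with $\mu$ monic, and put $N(X,Y)=Y^m\mu(X/Y)$. Define
$$F_1=X_1,\qquad F_{j+1}=N\big(F_j,\,X_{j+1}^{m^{j-1}}\big).$$
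Then $F_n$ is an $L$-definite form of degree $m^{n-1}$.
\end{lemma}

\begin{proof}
Over a field containing no root of $\mu$, the only zero of $N$ is $(0,0)$. By induction, the only zero of $F_j$ over that field is the trivial one.
\end{proof}

We write $K_0(\BP^{n-1}_\kappa)=\BZ[w]/(w^n)$ with $w=1-[\CO(1)]$. The class of a rational point is $(-w)^{n-1}$.

\begin{lemma}\label{modm}
Let $F$ be $L$-definite, let $Z\subset\BP^{n-1}_\kappa$ be its zero scheme and let $E=\BP^{n-1}_\kappa\setminus Z$. The reduction map $\BZ[w]/(w^n)\to(\BZ/m)[w]/(w^n)$ factors through the quotient $K_0(E)$.
\end{lemma}

\begin{proof}
By localization, we must show that the image of $G_0(Z)$ lies in $mK_0(\BP^{n-1}_\kappa)$. Let $T\subset Z$ be integral and closed. Since $L$ embeds in $\kappa(T)$, there is an integral closed subscheme of $T_L$ which is finite and birational over $T$. Induction on $\dim T$ now shows that the pushforward $G_0(Z_L)\to G_0(Z)$ is onto. On the other hand, the pushforward $K_0(\BP^{n-1}_L)\to K_0(\BP^{n-1}_\kappa)$ takes $[\CO(j)]$ to $m[\CO(j)]$.
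\end{proof}

In the next two statements, $(S,\mm)$ is a regular local ring of dimension $n$ with residue field $\kappa$, and $g\in\mm^e\setminus\mm^{e+1}$ has an $L$-definite initial form $F$. Put $G=K_0^{V(g)}(\Spec S)=G_0(S/gS)$. We show that length, taken modulo $m$, extends from modules of finite length to all of $G$.

\begin{lemma}\label{eps}
There is a homomorphism $\epsilon:G\to\BZ/m$ with $\epsilon([\kappa])=1$ and $\epsilon\circ\psi=2^n\epsilon$.
\end{lemma}

\begin{proof}
Consider the blowup ring $B=S[\mm^e/g]$ and the map $\pi:Y=\Spec B\to\Spec S$. The scheme $Y$ is open in the blowup of $\mm$, so it is regular. The ideal $I=\mm B$ is invertible and $I^e=gB$. It defines the divisor $E=\BP^{n-1}_\kappa\setminus Z$ of (\ref{modm}), and $I/I^2=\CO_E(1)$. Thus we have a map
$$\pi^*:G\to K_0^E(Y)\simeq K_0(E).$$
Let $\tau$ be the class of the complex $I\to B$. For $f\in\BZ[w]$, the element $f(1-[I])\tau$ of $K_0^E(Y)$ corresponds to $f(w)\in K_0(E)$. Every element has this form, and by (\ref{modm}) it determines $f$ modulo $(m,w^n)$.

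Let $\alpha\in G$ and write $\pi^*\alpha=f(1-[I])\tau$. The image of $\alpha$ in $K_0(S)=\BZ$ is zero. Forgetting supports and restricting to $E$, we get $wf(w)=0$ in $K_0(E)$. Hence there is a unique $\epsilon(\alpha)\in\BZ/m$ with
$$f(w)\equiv\epsilon(\alpha)(-w)^{n-1}\pmod{(m,w^n)}.$$
Clearly $\epsilon$ is additive. By (\ref{adams}), the polynomial attached to $\psi(\alpha)$ is
$$(2-w)f(2w-w^2)\equiv2^n\epsilon(\alpha)(-w)^{n-1}.$$
So $\epsilon\circ\psi=2^n\epsilon$.

The class $[\kappa]$ is represented by the Koszul complex of a regular system of parameters. These parameters give a split surjection $B^n\to I$, whose kernel $Q$ restricts to $\Omega_E(1)$. Therefore $\pi^*[\kappa]=\sum_j(-1)^j[\wedge^jQ]\,\tau$. The dual of $\Omega(1)$ on $\BP^{n-1}_\kappa$ has a section whose zero scheme is one rational point. Its Koszul complex gives $\sum_j(-1)^j[\wedge^j(\Omega(1))]=(-w)^{n-1}$. So $\epsilon([\kappa])=1$.
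\end{proof}

Put
$$m_n=\prod_{i=1}^{n-1}2^n(2^i-1),\qquad U_n(y)=\Big(\frac{y}{\log(1+y)}\Big)^n=1+\frac n2\,y+\frac{n(3n-5)}{24}\,y^2+\cdots .$$

\begin{proposition}\label{integral}
Assume that $m_n$ divides $m$. Let $v=[v_1,\ldots,v_n]$ be a system of parameters of $S$, and let $a$ be the length of $S/(v_1,\ldots,v_n)$. Suppose that $v$ is the first row of a right invertible $q\times n$ matrix over $S_g$, where $2\leq q\leq n$. Then the coefficients of $y,\ldots,y^{q-1}$ in $aU_n(y)$ are integers.
\end{proposition}

\begin{proof}
After multiplying the other rows by powers of $g$, we may assume that the matrix $(b_{ij})$ has entries in $S$. Let $\lambda_1,\ldots,\lambda_q$ be the coordinates on $\BP^{q-1}_S$. The $n$ linear forms $\sum_ib_{ij}\lambda_i$ have no common zero over $S_g$. Their Koszul complex is a tensor product of $n$ complexes $\CO(-1)\to\CO$, and it defines a class
$$\beta\in K_0^{V(g)}(\BP^{q-1}_S)=G\otimes\BZ[y]/(y^q),\qquad y=[\CO(-1)]-1 .$$
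The equality is the projective bundle formula for $G_0$ (\cite{Q}, \S7). Write $\beta=\sum_{i<q}\beta_iy^i$. Restricting to the section $\lambda=(1:0:\cdots:0)$, we find that $\beta_0$ is the class of the Koszul complex of $v$. Thus $\beta_0=a[\kappa]$.

By (\ref{adams}), $\psi(\beta)=(2+y)^n\beta$. Also $\psi(y)=2y+y^2$. Choose $u(y)\in\BZ[y]/(y^q)$ with constant term $a$ which reduces to $\sum_i\epsilon(\beta_i)y^i$ modulo $m$. Let $D$ be the linear operator
$$(Df)(y)=2^nf(2y+y^2)-(2+y)^nf(y)$$
on $\BQ[y]/(y^q)$, and let $\Lambda$ be the lattice with basis $y,\ldots,y^{q-1}$. The constant term of $Du$ is zero, so (\ref{eps}) gives $Du\in m\Lambda$. Since $\log(1+2y+y^2)=2\log(1+y)$, we also have $DU_n=0$. Hence
$$u-aU_n\in\Lambda\otimes\BQ\quad\text{and}\quad D(u-aU_n)\in m\Lambda .$$
On $\Lambda$ the operator $D$ is triangular, with diagonal entries $2^n(2^i-1)$ for $1\leq i<q$. Its determinant divides $m$. By Cramer's rule $u-aU_n\in\Lambda$, and the assertion follows.
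\end{proof}

We can now prove the general form of the first theorem.

\begin{theorem}\label{main1}
Let $R$ be a ring and let $\p$ be a prime ideal of height $n\geq3$ such that $S=R_\p$ is regular. Suppose that $\p$ is not maximal, or that $R/\p$ is finite. Let $x_1,\ldots,x_n\in R$ generate $\p S$. Then there exists $g\in(x_1,\ldots,x_n)R$, non-zero in $S$, with the following property.

Let $A$ be an $R$-algebra with an $R$-algebra map to $S_g$, such that $x=[x_1,\ldots,x_n]$ is unimodular over $A$; for instance, $A=R_g$. Then:

$(1)$ for positive integers $a_i$, the row $[x_1^{a_1},\ldots,x_n^{a_n}]$ is completable over $A$ if and only if $(n-1)!$ divides $a_1\cdots a_n$;

$(2)$ the $A$-module $P(x)$ is not extended from $R$;

$(3)$ if $P(x)$ has a free direct summand of rank $q-1$, then $U_n(y)$ has integer coefficients in degrees $<q$. In particular, $P(x)$ has no unimodular element if $n$ is odd, and no free summand of rank $2$ unless $24$ divides $n$.
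\end{theorem}

\begin{proof}
The residue field $\kappa$ of $S$ has a simple extension $L$ of degree $m=m_n$. This is clear if $\kappa$ is finite. If $\p$ is not maximal, then $\kappa$ has a discrete valuation by the Krull--Akizuki theorem, and we adjoin an $m$-th root of a uniformizer. Take the form $F_n$ of (\ref{form}), scale it to have coefficients in $R/\p$, and lift it to a form $\widetilde F$ over $R$. Put $g=\widetilde F(x_1,\ldots,x_n)$. Its initial form in $S$ is $L$-definite, so (\ref{integral}) applies.

Assertion (3) is the case $a=1$ of (\ref{integral}). For its last clause, note that $3n-5$ is prime to $24$ when $n$ is even.

In (1), sufficiency is (\ref{fact}). For necessity, use (\ref{integral}) with $q=n$ and $a=a_1\cdots a_n$. The substitution $y=\exp(z)-1$ shows that the coefficient of $y^{n-1}$ in $U_n$ is
$$\operatorname{Res}_{y=0}\frac{dy}{(\log(1+y))^n}=\operatorname{Res}_{z=0}\frac{\exp(z)\,dz}{z^n}=\frac1{(n-1)!}.$$
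So $(n-1)!$ divides $a$.

A module extended from $R$ becomes free over $S_g$, because $S$ is local. Thus (2) follows from (1) applied to $S_g$.
\end{proof}

\begin{remark}
The condition in (3) is the one found by Atiyah and Todd \cite{AT} for sections of complex Stiefel fibrations. For the universal stably free modules, restrictions of this kind go back to Raynaud \cite{Ra}; see also \cite{GW}. The point of (\ref{main1}) is the small dimension of the ring.
\end{remark}

\begin{corollary}\label{domains}
Theorem \ref{1a} holds. If $R$ is an affine domain over $\BR$, then $g$ can be chosen outside every real maximal ideal.
\end{corollary}

\begin{proof}
The regular locus of $R$ is open and non-empty. If $R$ is affine of dimension $n+1$, this locus contains a non-maximal prime of height $n$. If $R$ is finitely generated over $\BZ$ of dimension $n$, it contains a maximal ideal, which has height $n$ and finite residue field. Apply (\ref{main1}).

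Over $\BR$, take a Noether normalization $R_0=\BR[X_1,\ldots,X_n,T]\subset R$ and a non-zero $h\in R_0$ such that $R_h$ is \'etale over $R_0$. Choose $c_1\in\BC\setminus\BR$ and $c_2,\ldots,c_n\in\BR$ with $h(c_1,\ldots,c_n,T)\neq0$. Put $x_1=(X_1-c_1)(X_1-\ol c_1)$ and $x_i=X_i-c_i$ for $i>1$. These elements generate a prime of $R_0$ with quotient $\BC[T]$, and any prime $\p$ of $R$ above it satisfies the hypotheses of (\ref{main1}). Replace the resulting $g$, of order $e$, by $g^2+x_1^{2e+2}$. The new element is positive at every real point. Its initial form is the square of the old one, hence $L$-definite, so the proof of (\ref{main1}) applies to it.
\end{proof}

For polynomial rings we get explicit examples over the blowup rings studied in \cite{Mu} and \cite{K}.

\begin{corollary}\label{blow}
Let $R$ be a polynomial ring in $d\geq4$ variables over a field $k$. There is an $R$-regular sequence $g,f$ such that $R[f/g]$ has a non-free stably free module of rank $d-2$. If $k=\BR$, one can take $g$ without real zeros.
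\end{corollary}

\begin{proof}
Write $n=d-1$, $m=m_n$ and $R=k[X_1,\ldots,X_n,T]$. Take $x_i=X_i$ and
$$g_1=x_1,\qquad g_{j+1}=g_j^{\,m}-Tx_{j+1}^{m^j},\qquad g=g_n,\qquad f=1+x_2 .$$
For $k=\BR$, take instead $x_1=1+X_1^2$ and $g=g_n^2+x_1^{2m^{n-1}+2}$. In both cases $g$ has the property stated in (\ref{main1}) for $\p=(x_1,\ldots,x_n)$. Since $g$ is monic of positive degree in $X_1$, the sequence $g,f$ is regular. In $A=R[f/g]\subset(R_\p)_g$, the ideal $(x_1,\ldots,x_n)$ contains $g\cdot(f/g)=1+x_2$. So $x$ is unimodular over $A$, and $P(x)$ is not free.
\end{proof}

\section{Main Theorem 2}

We turn to Theorem \ref{1b}. The main task is to construct examples whose rank equals the dimension. We start with a difference class for nowhere vanishing sections.

Let $X$ be smooth and quasi-projective over a field $k$, and let $p:F\to X$ be a vector bundle of rank $N\geq1$ with a nowhere vanishing section $s$. Let $F^\times$ be the complement of the zero section. The class of the zero section is killed by the isomorphism $s^*:\CH^N(F)\to\CH^N(X)$. Hence (H1) and (H2) give an exact sequence
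$$0\to H^N(X)\stackrel{p^*}{\to}H^N(F^\times)\stackrel{\partial}{\to}\CH^0(X)\to0,$$
which is split by $s^*$. Let $\omega_s\in H^N(F^\times)$ be the unique class with $\partial\omega_s=1$ and $s^*\omega_s=0$. For a second nowhere vanishing section $s'$, define
$$\delta(s,s')=s'^*\omega_s\in H^N(X).$$

\begin{lemma}\label{delta}
$(1)$ $\delta$ is compatible with pullback and with isomorphisms of bundles.

$(2)$ $\delta(s,s'')=\delta(s,s')+\delta(s',s'')$.

$(3)$ If $N=1$ and $u$ is a unit, then $\delta(s,us)=u$.

$(4)$ Let $F=F_1\oplus F_2$ with $F_1\neq0$. Let $t$ be a section of $F_2$ transversal to the zero section, with zero scheme $i:W\to X$. If $s_1,s_1'$ are sections of $F_1$ without zeros on $W$, then
$$\delta\big((s_1,t),(s_1',t)\big)=i_*\,\delta(s_1|_W,s_1'|_W).$$
\end{lemma}

\begin{proof}
Part (1) follows from the uniqueness of $\omega_s$. The class $\omega_s-\omega_{s'}$ has boundary zero, so it comes from $X$, and applying $s'^*$ shows that it equals $p^*\delta(s,s')$. Applying $s''^*$ gives (2). In (3), $\omega_s$ is the fibre coordinate determined by $s$.

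For (4), let $O\simeq W$ be the zero section of $F_1|_W$ and let $U=F_1\setminus O$. Both $s_1$ and $s_1'$ are sections of $U\to X$. By (H2), an element of $H^N(U)$ is determined by its boundary in $\CH^0(W)$ and its pullback along $s_1$. The map $\iota:F_1\to F$, $\xi\mapsto(\xi,t)$, is transversal to the zero section, whose inverse image is $O$. Let $j:(F_1|_W)^\times\to U$ be the closed embedding. The two classes
$$\iota^*\omega_{(s_1,t)}\quad\text{and}\quad j_*\omega_{s_1|_W}$$
have boundary $1$ and pull back to $0$ along $s_1$. So they are equal. Now pull back along $s_1'$ and use (H1).
\end{proof}

The map in the next lemma is a version of the Chern class on $K_1$ \cite{G}. We construct it directly, because we need two exact formulas. From here on we view a unimodular row as a nowhere vanishing section of a trivial bundle, with matrices acting on the left. We write $e_1$ for the first basis vector.

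\begin{lemma}\label{rho}
Let $X=\Spec A$ be smooth over $k$ and let $d\geq1$. There is a homomorphism $\rho:K_1(A)\to H^{d+1}(X)$ such that

$(1)$ $\rho(\alpha)=\delta(e_1,\alpha e_1)$ for $\alpha\in\GL_{d+1}(A)$;

$(2)$ on the class of the automorphism $u\in k^*$ of a line bundle $\CL$, the value of $\rho$ is the product of $(-c_1(\CL))^d\in\CH^d(X)$ and $u\in H^1(X)$.
\end{lemma}

\begin{proof}
Let $\alpha$ be an automorphism of a vector bundle $E$ of positive rank. Let $\pi:\BP(E)\to X$ be the bundle of lines in $E$, let $h=c_1(\CO(1))$, and let $s$ be the tautological section of $\pi^*E\otimes\CO(1)$. It vanishes nowhere. Put
$$\rho(E,\alpha)=\pi_*\big(h^d\cdot\delta(s,\alpha s)\big)\in H^{d+1}(X).$$
By parts (1) and (2) of (\ref{delta}),
$$\delta(s,\alpha\alpha's)=\delta(s,\alpha s)+\delta(\alpha s,\alpha\alpha's)=\delta(s,\alpha s)+\delta(s,\alpha's).$$
So $\rho(E,\cdot)$ is a homomorphism. On $\BP(E\oplus E')$, the $E'$-component of $s$ vanishes transversally along $\BP(E)$. Part (4) of (\ref{delta}) and the projection formula give $\rho(E\oplus E',\alpha\oplus1)=\rho(E,\alpha)$. Hence $\rho$ defines a homomorphism on $K_1(A)=\GL(A)^{\rm ab}$, whose value on the class of $(E,\alpha)$ is $\rho(E,\alpha)$.

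If $E=\CO_X^{d+1}$, then $h^d$ is the class of the section of $\pi$ given by $e_1$. This proves (1). If $E=\CL$, then $\BP(E)=X$ and $h=-c_1(\CL)$, so (2) follows from part (3) of (\ref{delta}).
\end{proof}

Now let $L=k(\theta)$ be an extension of degree $m\geq2$, and let $\mu$ be the minimal polynomial of $\theta$. Let $C$ be the affine curve obtained from $\BP^1_k$ by removing the closed point $\mu=0$. For $d\geq2$, put
$$X=C^d\subset\ol X=(\BP^1_k)^d,\qquad A_{L/k,d}=\CO(X).$$
This is a smooth rational affine domain of dimension $d$. For $L/k=\BC/\BR$, the variety $X$ is a product of $d$ circles.

\begin{lemma}\label{kone}
The group $K_1(A_{L/k,d})$ is generated by the classes of the automorphisms $u\in k^*$ of the line bundles $\CO(b_1,\ldots,b_d)|_X$.
\end{lemma}

\begin{proof}
Let $Z=\ol X\setminus X$. By \cite{Q}, we have $K_1(\ol X)=k^*\otimes K_0(\ol X)$ and an exact sequence
$$K_1(\ol X)\to K_1(X)\to G_0(Z)\to K_0(\ol X).$$
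It suffices to prove that the last map is injective. Let $z_1,\ldots,z_d$ be the coordinates and let $y_i$ be the class of the structure sheaf of $\{z_i=0\}$. The products $y_I=\prod_{i\in I}y_i$, for $I\subset\{1,\ldots,d\}$, form a basis of $K_0(\ol X)$.

For non-empty $I$, consider the subscheme of $\ol X_L$ defined by $z_j=\theta$ for all $j\in I$. It maps isomorphically onto a closed subscheme $T_I$ of $Z$, and $[\CO_{T_I}]=my_I$ in $K_0(\ol X)$.

The scheme $Z$ is the union of the $T_{\{i\}}\simeq(\BP^1_L)^{d-1}$. Inside $T_{\{i\}}$, the $T_I$ with $i\in I$ are obtained by setting any subset of the remaining coordinates equal to the $L$-rational value $\theta$. Their classes therefore form a basis of $G_0(T_{\{i\}})$. Thus the classes $[\CO_{T_I}]$ generate $G_0(Z)$. Their images $my_I$ are linearly independent, which proves injectivity.
\end{proof}

\begin{theorem}\label{torus}
Let $A=A_{L/k,d}$. There is a surjection
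$$\Um_{d+1}(A)/\GL_{d+1}(A)\longrightarrow k^*\big/\big(N_{L/k}(L^*)\,(k^*)^{d!}\big)$$
which sends the completable rows to $1$. In particular, if the group on the right is non-trivial, then $A$ has a non-free stably free module of rank $d$.
\end{theorem}

\begin{proof}
Call the group on the right $\Gamma$. We claim that $(u_x)\mapsto\prod_xN_{k(x)/k}(u_x)$ defines, through (H4), a homomorphism $\phi:H^{d+1}(X)\to\Gamma$. Take an element of $K_2$ of the function field of a curve in $X$. By Weil reciprocity on the closure of this curve in $\ol X$, the product of the norms of its tame symbols at points of $X$ is inverse to the corresponding product over points of $\ol X\setminus X$. The residue field at each of the latter points contains a copy of $L$, so that product lies in $N_{L/k}(L^*)$. This proves the claim.

On $\ol X$, the class $c_1(\CO(b_1,\ldots,b_d))^d$ is $d!\,b_1\cdots b_d$ times the class of a rational point. By part (2) of (\ref{rho}), $\phi\rho$ takes each generator in (\ref{kone}) to the class of a $d!$-th power. So $\phi\rho$ is trivial on $K_1(A)$.

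For $v\in\Um_{d+1}(A)$, put $\Phi(v)=\phi(\delta(e_1,v))$. Then $\Phi(e_1)=1$. For $\alpha\in\GL_{d+1}(A)$ we have
$$\delta(e_1,\alpha v)=\delta(e_1,\alpha e_1)+\delta(\alpha e_1,\alpha v)=\rho(\alpha)+\delta(e_1,v).$$
Hence $\Phi$ is constant on $\GL_{d+1}(A)$-orbits.

It remains to prove that $\Phi$ is onto. If $k$ is finite, $\Gamma$ is trivial. Otherwise choose distinct $c_1,\ldots,c_m\in k$ and put
$$f_i=\frac{(z_i-c_1)\cdots(z_i-c_m)}{\mu(z_i)}\in A .$$
The functions $f_1,\ldots,f_d$ vanish transversally, on a set $W$ of $m^d$ rational points. Given $u\in k^*$, choose $a\in A$ with value $u$ at one point of $W$ and value $1$ at the others. The rows $v=[a,f_1,\ldots,f_d]$ and $v_0=[1,f_1,\ldots,f_d]$ are unimodular, and $v_0$ is completable. Parts (2), (3) and (4) of (\ref{delta}) give
$$\Phi(v)=\Phi(v_0)\,\phi(\delta(v_0,v))=\prod_{x\in W}a(x)=u .\qedhere$$
\end{proof}

\begin{remark}\label{examples}
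Let $d\geq2$. If $k$ is a $p$-adic field and $L$ is unramified of degree $d!$, the group in (\ref{torus}) is cyclic of order $d!$. If $L/k$ is a quadratic extension of number fields, the group is infinite, since infinitely many primes are inert. So one smooth rational affine $k$-variety of dimension $d$ carries infinitely many non-isomorphic stably free modules of rank $d$. For $\BC/\BR$ the group has order $2$. Thus
$$\BR[X_1,Y_1,\ldots,X_d,Y_d]/(X_1^2+Y_1^2-1,\ldots,X_d^2+Y_d^2-1)$$
has a non-free stably free module of rank $d$ for every $d\geq2$, including $d=3$ and $d=7$.
\end{remark}

\begin{proposition}\label{upper}
Let $k$ be any field and let $r\geq2$.

$(1)$ $d(k,r)\leq r+2$.

$(2)$ If $\cd_\ell k\geq1$ for some prime $\ell\leq r$, then $d(k,r)\leq r+1$.

$(3)$ If $\cd_\ell k\geq2$ for some prime $\ell\leq r$, then $d(k,r)\leq r$.

$(4)$ If $r+1$ is prime and $\cd_{r+1}k\geq2$, then $d(k,r)\leq r+1$.
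\end{proposition}

\begin{proof}
For (1), apply Theorem \ref{1a} to a polynomial ring in $r+2$ variables. In the other cases we may work over a finite separable extension $k'$ of $k$, since smooth affine $k'$-algebras are smooth affine over $k$. The facts from Galois cohomology used below are in \cite{Se}.

(2) Some finite Galois extension of $k$ has degree divisible by $\ell$. So there is a cyclic extension $L/k'$ of degree $\ell$. Let $s$ be a variable. Every norm from $L(s)$ to $k'(s)$ has $s$-adic order divisible by $\ell$, and so does every $r!$-th power. By (\ref{torus}), there is a non-completable row of length $r+1$ over $A_{L/k',r}\otimes_{k'}k'(s)$. It is defined and unimodular over $A_{L/k',r}[s,1/h]$ for some non-zero $h\in k'[s]$. This ring is smooth of dimension $r+1$, and the row is not completable over it.

(3) The hypothesis forces $\ell\neq\operatorname{char}k$. Let $k_\ell$ be the fixed field of a Sylow $\ell$-subgroup of the absolute Galois group. It contains the $\ell$-th roots of unity, and $H^2(k_\ell,\BZ/\ell)\neq0$. So $\Br(k_\ell)$ has a non-zero class. This class is split by a finite tower of cyclic extensions of degree $\ell$. For the step $K\subset K(\theta)$ at which it becomes zero, we get
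$$K^*/N(K(\theta)^*)\simeq\Br(K(\theta)/K)\neq0 .$$
Choose $u\in K^*$ which is not a norm. Let $k'$ be generated over $k$ by $u$ and the coefficients of the minimal polynomial of $\theta$ over $K$, and put $L=k'(\theta)$. Then $[L:k']=\ell$ and $u\notin N_{L/k'}(L^*)$. All $r!$-th powers in $k'^*$ are norms, because $\ell\leq r$. Now apply (\ref{torus}) to $A_{L/k',r}$.

(4) By (3), there is a non-completable row $v$ of length $r+2$ over a smooth algebra $A$ of dimension $\leq r+1$. Since $r+2$ is even, $(v_2,-v_1,v_4,-v_3,\ldots)$ is a unimodular element of $P(v)$. So $P(v)\simeq P\oplus A$, where $P$ is stably free of rank $r$ and is not free.
\end{proof}

The opposite inequality needs a small extension of (\cite{FRS}, Theorem 7.5). We follow the proof given there and insert a transfer.

\begin{proposition}\label{lower}
Let $r\geq2$ and let $k$ be a perfect field of characteristic $0$ or $>r+1$. Suppose that $\cd_\ell k=0$ for all primes $\ell\leq r$ and $\cd_\ell k\leq1$ for all primes $\ell\leq r+1$. Then stably free modules of rank $r$ over a smooth affine $k$-domain $A$ of dimension $r+1$ are free.
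\end{proposition}

\begin{proof}
Every finite extension of $k$ has degree prime to $r!$. In particular $k$ is infinite and all its elements are squares. By (\ref{known}) and (\ref{suslin}), the given module is $P(v)$ for some $v\in\Um_{r+1}(A)$. By Swan's Bertini theorem \cite{Sw}, we may assume after elementary transformations that $B=A/(v_4,\ldots,v_{r+1})$ is zero or smooth of pure dimension $3$. (For $r=2$, $B=A$.) If $B=0$, then $v$ is clearly completable, so assume $B\neq0$.

We claim that $W_E(B)$ is divisible by $r!$. Let $\xi\in W_E(B)$. By (\ref{frs}), the image of $\xi$ is divisible by $r!$ in $W_E(B\otimes_kK)$ for some finite extension $K/k$, of degree $e$ say. The trace form of $K$ has an orthonormal basis, and in this basis $K$ embeds in the symmetric matrices of $M_e(k)$. We obtain ring homomorphisms
$$M_j(B\otimes_kK)\to M_e(k)\otimes_kM_j(B)=M_{ej}(B),\qquad H\mapsto H^\natural .$$
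They commute with transposition and preserve elementary groups. If $H$ has entries in $B$, then $H^\natural$ is the orthogonal sum of $e$ copies of $H$. On alternating matrices of even size they respect orthogonal sums up to a permutation of blocks of even size, which is elementary. They also preserve the condition that the Pfaffian is $1$. Indeed, this can be checked over the residue fields of $B$, where $H$ becomes elementarily congruent to the standard matrix. So we get a homomorphism $W_E(B\otimes_kK)\to W_E(B)$ which takes the image of $\xi$ to $e\xi$. As $e$ is prime to $r!$, the claim follows.

By the claim, (\ref{rk}) and part (2) of (\ref{frs}), the image of $[v_1,v_2,v_3]$ in $\Um_3(B)$ is elementarily equivalent to a row $[\ol b_1^{\,r!},\ol b_2,\ol b_3]$ with $b_i\in A$. Elementary matrices lift to $A$, so $v$ is elementarily equivalent to $[b_1^{r!},b_2,b_3,v_4,\ldots,v_{r+1}]$. This row is completable by (\ref{fact}).
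\end{proof}

We now reach the second main theorem. It is Theorem \ref{1b}, with the three cases written as one formula.

\begin{theorem}\label{main2}
For every field $k$ and every $r\geq2$,
$$d(k,r)\ \leq\ \min_{\ell\ {\rm prime},\ \ell\leq r+1}\Big(\max(r,\ell)+2-\min(2,\cd_\ell k)\Big).$$
Equality holds if $k$ is perfect of characteristic $0$ or $>r+1$.
\end{theorem}

\begin{proof}
The inequality is (\ref{upper}). Denote its right side by $M$, so that $r\leq M\leq r+2$. Assume $k$ is as in the last sentence, and let $P$ be stably free of rank $r$ over a smooth affine $k$-algebra $A$ of dimension $d<M$. We may assume that $A$ is a domain. If $d<r$, then $P$ is free by Bass's theorem. If $d=r$, then $M>r$ means that $\cd_\ell k\leq1$ for all $\ell\leq r$. Here $P\oplus A$ is free by Bass's theorem, and $P$ is free by (\ref{suslin}). If $d=r+1$, then $M=r+2$, which is the hypothesis of (\ref{lower}). So $P$ is free in all cases.
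\end{proof}

\begin{corollary}\label{converse}
Let $k$ be a perfect field of any characteristic and let $d\geq2$. Stably free modules of rank $d$ are free over all affine $k$-algebras of dimension $d$ if and only if $\cd_\ell k\leq1$ for every prime $\ell\leq d$.
\end{corollary}

\begin{proof}
Combine Bass's theorem and (\ref{suslin}) with part (3) of (\ref{upper}).
\end{proof}

\begin{corollary}\label{cancel}
Let $k$ be a field of characteristic $0$. Put $c=\min(2,\cd k)$, and let $\ell_0$ be the least prime with $\cd_{\ell_0}k\geq c$. For $r\geq\ell_0$ and any $d$, the following are equivalent.

$(1)$ Over every smooth affine $k$-algebra of dimension $d$, all projective modules of rank $r$ are cancellative.

$(2)$ Over every such algebra, all stably free modules of rank $r$ are free.

$(3)$ $r\geq d-1+c$.
\end{corollary}

\begin{proof}
Clearly (1) implies (2). By (\ref{upper}), $d(k,r)\leq r+2-c$, so (2) implies (3). Finally, (3) implies (1) by (\ref{known}), since $c=0$ means that $k$ is algebraically closed.
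\end{proof}

\end{document}
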